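\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Wr}{\mathcal{W}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\meas}{\operatorname{meas}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\upsb}{$\upsilon$-And~$\mathbf{b}$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{\bf KAM tori without twist conditions:\\
from the dynamical models of \upsb\\ to Herman's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

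\begin{document}
\maketitle

\begin{abstract}
\noindent
Mastroianni and Locatelli gave computer-assisted proofs of the existence
of KAM tori in two secular models of the exoplanet \upsb. These are
analytic systems with two degrees of freedom and a quasi-periodic
forcing. We prove that in every such system each KAM torus is surrounded
by a set of KAM tori having Lebesgue density one, with no smallness or
non-degeneracy hypothesis. The proof covers every analytic Hamiltonian
that depends on the actions through at most three linear forms. The
number three is optimal: with four linear forms, and for any Diophantine
frequency vector, we construct an analytic KAM torus having a
neighborhood from which almost every orbit escapes. In particular,
Herman's conjecture on the accumulation of an analytic KAM torus by a
positive measure of invariant tori is true with three degrees of freedom
and false with four or more.
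\end{abstract}

\section{Introduction}

When a planetary system contains a few dominant bodies, their motion can
be computed first and then imposed on the lighter ones. The outcome is a
Hamiltonian with $n$ degrees of freedom (hereafter, DOF) which depends on
time through $m$ angles; it is said to have $n+m/2$ DOF. Mastroianni and
Locatelli introduced a Secular Quasi-Periodic Restricted (hereafter,
SQPR) model of this kind for the innermost planet of the
$\upsilon$-Andromed{\ae} system~\cite{ML0}. In~\cite{ML} they reduced it
to $2+2/2$ DOF and proved, with the aid of a computer, that a truncation
of it has KAM tori, both with and without relativistic corrections.
Another constructive approach to forced systems is developed
in~\cite{CHP}.

In these dimensions a torus does not separate the phase space. Its
meaning for stability therefore depends on what surrounds it, and one
would like to know that a nearby initial condition lies, with probability
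close to one, on another torus. This is classical under a twist condition
(see~\cite{Pos}, and~\cite{MG} for finer results). Herman~\cite{Her}
conjectured that, for analytic systems, no such condition is needed in
order to get a positive measure of tori. We consider the conjecture in
the form given in~\cite{EFK,FK}: \emph{a KAM torus of an analytic
Hamiltonian is accumulated by a set of KAM tori of positive measure}.

With two DOF this follows from the work of R\"ussmann~\cite{Rus}. In any
dimension, Eliasson, Fayad and Krikorian~\cite{EFK} proved that an
analytic KAM torus is never isolated. They obtained positive measure when
the Birkhoff normal form is either non-degenerate in the sense of
R\"ussmann or completely degenerate. As far as we know, the intermediate
cases have remained open, even with three DOF. Counterexamples are known
in the smooth category~\cite{EFK,FS} and, in the analytic one, for
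Liouville frequencies~\cite{FF}. A proof of the analogous conjecture for
elliptic equilibria is proposed in the preprints~\cite{Gar,GvS}, the
first of which also asserts that the case of a torus is similar. Our
second result shows that the statement for tori fails in general.

Let us call \emph{rank} of a Hamiltonian the number of independent linear
forms in the actions on which it depends. With $d$ DOF the rank is at
most $d$, and with $2+m/2$ DOF it is at most three, whatever $m$ is. We
prove the following.
\begin{itemize}
\item If the rank is at most three, KAM tori have density one at every
KAM torus, also when external parameters are allowed to vary
(Theorem~\ref{thm:pos}). This applies to the tori of~\cite{ML}
(Corollary~\ref{cor:ups}), and it proves Herman's conjecture with three
DOF.
\item For every $d\ge4$ and every Diophantine $\omega^*\in\R^d$ there is
an analytic Hamiltonian of rank four with a KAM torus of frequency
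$\omega^*$, in a neighborhood of which every invariant set has measure
zero (Theorem~\ref{thm:neg}).
\end{itemize}
Neither theorem relies on a computer. The first one is asymptotic: it
gives no numerical size for the neighborhood, and it does not remove the
truncations made in~\cite{ML}. For a particular torus whose twist has
been verified, its conclusion is within reach of classical KAM theory;
what is new is that the existence of the torus is sufficient. We do not
treat elliptic equilibria, nor the subclass of rank four formed by the
systems with $3+m/2$ DOF.

The positive result starts from Herman's counterterm method, as used
in~\cite{EFK}, which we implement with the iteration of~\cite{Pos}. The
main point is that the frequency map, when it is infinitely tangent to a
line, either follows that line or has a curvature which cannot be too
small. To show this we use complex frequencies and harmonic measure.
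Related uses of these tools in KAM theory are found in~\cite{CMS}
and~\cite{Kri}. From~\cite{EFK,FF} the counterexample borrows the idea of
a first integral that steers the frequencies along resonances. To do so
within the analytic class, we realize a Wolff--Denjoy series with rapidly
decreasing residues (see~\cite{Wol,Sib}) as a rotation number. The poles
are placed at complex resonances, and the realization is in the spirit of
the dressing method~\cite{ZS}.

The material is arranged in four further sections.
Section~\ref{sec:model} describes the class of models.
Section~\ref{sec:KAM} constructs the Kolmogorov normal form for complex
frequencies. Section~\ref{sec:pos} deals with rank three and with \upsb.
Section~\ref{sec:neg}, which can be read independently of the previous
two, contains the counterexample.

\section{The class of Hamiltonian models}
\label{sec:model}

We use action-angle variables $(P,Q)\in\R^d\times\T^d$, with
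$\T=\R/2\pi\Z$. The symbol $|k|$ denotes the $l_1$-norm of $k\in\Z^d$,
and $\|\cdot\|$ is the maximum norm. The letters $C$ and $c$ stand for
positive constants that may change from line to line. A vector
$\omega^*\in\R^d$ is Diophantine if, for some $\gamma,\tau>0$,
\begin{equation}\label{eq:dio}
|k\cdot\omega^*|\ge\gamma|k|^{-\tau}\qquad\forall\,k\in\Z^d\setminus\{0\}.
\end{equation}
A \emph{KAM torus} is a Lagrangian torus with an analytic parametrization
$\theta\mapsto(p(\theta),q(\theta))$, where $q$ is a diffeomorphism of
$\T^d$ homotopic to the identity, on which the flow is
$\theta\mapsto\theta+t\omega^*$ with $\omega^*$ Diophantine. A set has
\emph{density one} at a compact submanifold if its relative measure in
the $\delta$-neighborhood of the submanifold tends to one as
$\delta\to0$. This notion is invariant under diffeomorphisms.

The \emph{rank} of $H$ is the dimension of the smallest linear subspace
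$V\subset\R^d$ such that
\begin{equation}\label{eq:V}
\partial_PH(P,Q)\in V\qquad\text{for all }(P,Q).
\end{equation}
Condition~\eqref{eq:V} says that $\xi\cdot Q$ is constant along the
motions for every $\xi\perp V$. A Hamiltonian with $n+m/2$ DOF, namely
\begin{equation}\label{eq:forced}
H=h(P_1,\dots,P_n,Q)+\omega_{n+1}P_{n+1}+\dots+\omega_{n+m}P_{n+m},
\end{equation}
has rank at most $n+1$.

\begin{lemma}\label{lem:coord}
Let $H$ satisfy~\eqref{eq:V} and have a KAM torus of frequency
$\omega^*$. Then $\omega^*\in V$, and there is an analytic canonical
change of variables which sends the torus to $\{P=0\}$, brings $H$ to the
form $\mathrm{const}+\omega^*\cdot P+\Oc(\|P\|^2)$, and preserves
property~\eqref{eq:V} for every Hamiltonian.
\end{lemma}

\begin{proof}
Put $Q=q(Q')$ and $P=p(Q')+Dq(Q')^{-T}P'$. This map is canonical because
the torus is Lagrangian, and on $P'=0$ we have $\dot P'=0$,
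$\dot Q'=\omega^*$. If $\xi\perp V$, then $\xi\cdot q(\theta+t\omega^*)$
does not depend on $t$. Hence $\xi\cdot\omega^*=0$ and, the orbits being
dense, $\xi\cdot(q(\theta)-\theta)$ is constant. Thus $\xi\cdot Q$ and
$\xi\cdot Q'$ differ by a constant.
\end{proof}

The truncated SQPR Hamiltonians $\mathcal H^{(6)}$ and
$\mathcal H^{(6)}_{GR}$ of~\cite{ML} have the form~\eqref{eq:forced} with
$n=m=2$. Theorems~5.1 and~6.1 of~\cite{ML} provide, by Kolmogorov's
algorithm, a KAM torus for each $\omega$ which lies in an explicit ball
of radius $2\times10^{-15}$ in $\R^4$ and satisfies~\eqref{eq:dio} with
$\tau=4$ and an explicit $\gamma$. We call such vectors
\emph{certified}. One point of interpretation is needed. Since
$\dot Q_3$ and $\dot Q_4$ are constant, the last two frequencies of a
torus must equal the forcing ones, so a single Hamiltonian cannot carry
all these tori. The statements have to be read with the numerical values
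of the forcing frequencies matched to $\omega$. We write
$\mathcal H_\omega$ for the Hamiltonian of type~\eqref{eq:forced} which
carries the torus with certified frequency $\omega$. These results are
used only in Corollary~\ref{cor:ups}.

\section{Construction of the Kolmogorov normal form with complex
frequencies}
\label{sec:KAM}

Let $H_\mu(P,Q)$ be real analytic in $(P,Q)$ and in a parameter
$\mu\in\R^l$, $l\ge0$. We assume that every $H_\mu$
satisfies~\eqref{eq:V} with the same $V$, and that
$H_0=\omega^*\cdot P+\Oc(\|P\|^2)$ with $\omega^*$ as in~\eqref{eq:dio}.
Fix $\kappa>0$ such that $\gamma|k|^{-\tau}\ge4\kappa e^{-|k|^{1/4}}$ for
all $k\ne0$. With $V_\C$ the complexification of $V$, define for
$K\le\infty$
\[
\Dc_K=\big\{\omega\in V_\C:\ |k\cdot\omega|\ge\kappa e^{-|k|^{1/4}}
\ \text{ for }0<|k|\le K\big\}.
\]
It will be essential that such small divisors are allowed.

We translate the actions by a vector $I$ and write $a=(I,\mu)$. There are
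$\sigma,C_0>0$ such that, for small $r_0$, the function
$f_0=H_\mu(I+P,Q)-\omega^*\cdot(I+P)$ is holomorphic and bounded by
$C_0r_0^2$ when $\|P\|<r_0$, $\|\Im Q\|<\sigma$ and $a$ belongs to the
complex polydisc $\mathcal A=\{\|I\|<r_0,\ \|\mu\|<r_0^2\}$. For a large
number $L_0$, set
\begin{gather*}
L_j=(5/4)^jL_0,\qquad \eps_j=e^{-L_j},\qquad K_j=L_j^2,\qquad
h_j=e^{-2\sqrt{L_j}},\\
\sigma_j=\frac\sigma2\Big(1+\frac1{j+1}\Big),\qquad
\delta_j=\sigma_j-\sigma_{j+1},\qquad
r_0=\frac{\eps_0}{C_0},\qquad r_{j+1}=\eps_j^{1/2}r_j,\\
\mathcal U_j=\big\{\|P\|<r_j,\ \|\Im Q\|<\sigma_j,\ a\in\mathcal A,\
\omega\in V_\C,\ \dist(\omega,\Dc_{K_j})<h_j\big\}.
\end{gather*}
We write $X\lessdot Y$ if $X\le e^{C\sqrt{L_j}}Y$ with $C$ independent of
$j$ and $L_0$. Thus $\delta_j^{-1},h_j^{-1},K_j\lessdot1$. All the
estimates below hold for every $j$, provided $L_0$ is large enough.

\subsection{The generic normalization step}

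We construct canonical maps $\Psi_j(\cdot\,;a,\omega)$ and vectors
$\lambda_j(a,\omega)\in V_\C$, holomorphic on $\mathcal U_j$ and
commuting with complex conjugation, such that
\begin{equation}\label{eq:ind}
\big(H_\mu(I+P,Q)+\lambda_j\cdot P\big)\circ\Psi_j
=e_j(a,\omega)+\omega\cdot P+f_j,\qquad
|f_j|\le\eps_jr_j,\quad\partial_Pf_j\in V_\C .
\end{equation}
For $j=0$ this holds with $\Psi_0=\mathrm{id}$ and
$\lambda_0=\omega-\omega^*$.

\subsubsection*{First substep: removal of the terms affine in the actions}

Let $g$ be the Taylor polynomial of degree one of $f_j$ at $P=0$,
truncated to the harmonics $|k|\le K_j$, and let $\langle g\rangle$ be
its average over $Q$. On $\mathcal U_j$ the divisors with
$0<|k|\le K_j$ satisfy
\[
|k\cdot\omega|\ge\kappa e^{-\sqrt{L_j}}-K_jh_j
\ge\tfrac12\kappa e^{-\sqrt{L_j}} .
\]
So the homological equation $\{\omega\cdot P,\chi\}+g=\langle g\rangle$
has a solution with zero average, and $|g|,|\chi|\lessdot\eps_jr_j$ for
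$\|P\|<r_j$, $\|\Im Q\|<\sigma_j-\delta_j/4$. On the same strip, for
$\|P\|<2r_{j+1}$, the Taylor and Fourier remainders give
\[
|f_j-g|\lessdot\big((r_{j+1}/r_j)^2+e^{-K_j\delta_j/8}\big)\eps_jr_j
\lessdot\eps_j^2r_j .
\]
By Cauchy's estimates, $\|\partial_Q\chi\|\lessdot\eps_jr_j$ and
$\|\partial_P\chi\|\lessdot\eps_j$ for $\|P\|<r_j/2$,
$\|\Im Q\|<\sigma_j-\delta_j/2$, and the same holds for $g$. Hence, for
$0\le t\le1$, the flow $\Phi^t$ of $\chi$ maps
$\{\|P\|<r_{j+1},\,\|\Im Q\|<\sigma_{j+1}\}$ into
$\{\|P\|<2r_{j+1},\,\|\Im Q\|<\sigma_j-\delta_j/2\}$. We obtain
$(\omega\cdot P+f_j)\circ\Phi^1=\omega\cdot P+\langle g\rangle+\hat f$,
where
\[
\hat f=\int_0^1\{(1-t)\langle g\rangle+tg,\chi\}\circ\Phi^t\,dt
+(f_j-g)\circ\Phi^1 .
\]
Therefore $|\hat f|\lessdot\eps_j^2r_j=\eps_j^{3/2}r_{j+1}$, which
implies $|\hat f|\le\eps_{j+1}r_{j+1}$. The functions $f_j,g,\chi$ are
invariant under the translations of $P$ along $V^\perp$, so $\Phi^t$
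commutes with these translations and $\partial_P\hat f\in V_\C$.

\subsubsection*{Second substep: correction of the frequency}

Write $\langle g\rangle=e'(a,\omega)+b(a,\omega)\cdot P$. Then
$b\in V_\C$ and $\|b\|\le\eps_j$. Since $h_{j+1}\le h_j/4$ and
$\eps_j/h_j$ is small, the contraction principle gives, on
$\mathcal U_{j+1}$, a holomorphic solution $\omega'(a,\omega)$ of
$\omega'+b(a,\omega')=\omega$ with $\|\omega'-\omega\|\le\eps_j$. We
define $\Psi_{j+1}$, $\lambda_{j+1}$, $f_{j+1}$ at $(a,\omega)$ as
$\Psi_j\circ\Phi^1$, $\lambda_j$, $\hat f$ at $(a,\omega')$. This
proves~\eqref{eq:ind} for $j+1$.

\subsection{Convergence and dependence on the parameters}

Denote by $\Psi_j^P,\Psi_j^Q$ the components of $\Psi_j$. By
construction, $\Psi_j^P/r_0$, $\Psi_j^Q-Q$ and $\lambda_j-\lambda_0$ are
bounded by one on $\mathcal U_j$. Cauchy's estimates then give, on
$\mathcal U_{j+1}$,
\begin{equation}\label{eq:incr}
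r_0^{-1}\|\Psi^P_{j+1}-\Psi^P_j\|+\|\Psi^Q_{j+1}-\Psi^Q_j\|
+\|\lambda_{j+1}-\lambda_j\|\lessdot\eps_j .
\end{equation}
Choose smooth functions $\zeta_j:V_\C\to[0,1]$, invariant under
conjugation, equal to one near $\Dc_{K_j}$, supported in the
$h_j/2$-neighborhood of this set, and with derivatives of order $N$
bounded by $C_Nh_j^{-N}$. Put
\[
\Lambda_j=\lambda_0+\sum_{i=1}^j\zeta_i(\lambda_i-\lambda_{i-1}),\qquad
Z(\theta;a,\omega)=(I,\theta)+\sum_{i\ge1}\zeta_i\,
(\Psi_i-\Psi_{i-1})(0,\theta;a,\omega),
\]
and $\Lambda=\lim\Lambda_j$. Smoothness will always refer to the real and
imaginary parts of the variables. We have obtained the following
statement.

\begin{proposition}\label{prop:KAM}
The maps $\Lambda_j$, $\Lambda$ and $Z$ are $C^\infty$ for
$a\in\frac12\mathcal A$, $\omega\in V_\C$, $\theta\in\T^d$, and are real
for real arguments. The first two take values in $V_\C$. Moreover:
\begin{itemize}
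\item[(a)] at $a=0$ we have $\Lambda_j=\Lambda=\omega-\omega^*$ and
$Z=(0,\theta)$, and $\partial_IZ^P$ is invertible;
\item[(b)] $\|\Lambda-\Lambda_j\|_{C^N}\le C_Ne^{-L_j/2}$ for all $j$ and
$N$;
\item[(c)] the differential of $\Lambda_j$ is complex linear wherever
$\omega\in\Dc_{K_j}$, and that of $\Lambda$ wherever
$\omega\in\Dc_\infty$;
\item[(d)] if $a$ is real, $\omega\in\Dc_\infty$ is real and Diophantine,
and $\Lambda(a,\omega)=0$, then $Z(\cdot\,;a,\omega)$ parametrizes a KAM
torus of $H_\mu$.
\end{itemize}
\end{proposition}

\begin{proof}
Smoothness and (b) follow from~\eqref{eq:incr}, since $N$ derivatives
cost a factor at most $C_Nh_{j+1}^{-N}$. Near $\Dc_{K_j}$ we have
$\Lambda_j=\lambda_j$, and this together with (b) gives (c). If $a=0$,
then $f_0=\Oc(\|P\|^2)$, so $g=0$ at every step. Also, by~\eqref{eq:incr},
$Z^P-I$ is much smaller than $r_0$ on $\mathcal A$, so $\partial_IZ^P$ is
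close to the identity. This proves (a).

Finally, let $a$ and $\omega\in\Dc_\infty$ be real. By~\eqref{eq:ind},
the vector field of $H_\mu(I+P,Q)+\lambda_j\cdot P$ at $\Psi_j(0,\theta)$
differs from $\partial_\theta\Psi_j(0,\theta)\,\omega$ by
$D\Psi_j\,(-\partial_Qf_j,\partial_Pf_j)$. The latter is $\Oc(\eps_j)$,
because $\partial_P\Psi_j=\Oc(1/r_j)$ and $\partial_Q\Psi_j=\Oc(1)$ at
these points. The maps $\Psi_j(0,\cdot)$ are Lagrangian, stay close to
$\theta\mapsto(0,\theta)$ and converge uniformly on
$\|\Im\theta\|<\sigma/2$. Passing to the limit gives (d).
\end{proof}

\section{KAM stability of the Hamiltonians with rank at most three}
\label{sec:pos}

From now on $\dim V\le3$. By Proposition~\ref{prop:KAM}(a), the equation
$\Lambda(a,\Omega(a))=0$ defines a smooth map $\Omega$ near $a=0$, with
$\Omega(0)=\omega^*$. Call a real $a$ \emph{good} if $\Omega(a)$ is
Diophantine and belongs to $\Dc_\infty$. Our goal is to prove that, for
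every real vector $e\neq0$,
\begin{equation}\label{eq:goal}
\meas\{x\in[\delta,2\delta]:\ xe\text{ is not good}\}=o(\delta)
\qquad\text{as }\delta\to0 .
\end{equation}

\subsection{The frequency map along a ray}

Put $a=ze$, with $z=x+iy$ small. Choose a complement $W$ of $\R\omega^*$
in $V$, and write $\omega=\varsigma(\omega^*+w)$, with $w\in W_\C$ small
and $\varsigma\in\C$ close to one. We solve the $\omega^*$-component of
the equation $\Lambda=0$ for $\varsigma$ and substitute the result in the
other component. This leaves an equation in $W_\C$,
\[
F(z,w)=0,\qquad\text{with}\quad F(0,w)=w,
\]
whose solution we denote by $w(z)$. In the same way $\Lambda_j$ defines
$F_j$ and $w_j$. By Proposition~\ref{prop:KAM}(a)--(b) and the implicit
function theorem, all these maps are smooth on a neighborhood of the
origin independent of $j$, they are real for real arguments, and
\begin{equation}\label{eq:wj}
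\|w-w_j\|_{C^N}\le C_Ne^{-L_j/2},\qquad
\|w(z)\|+\|w_j(z)\|\le C|z| .
\end{equation}

Say that $w\in W_\C$ is \emph{$K$-nonresonant} if
$|k\cdot(\omega^*+w)|\ge2\kappa e^{-|k|^{1/4}}$ for $0<|k|\le K$. In this
case $\varsigma(\omega^*+w)\in\Dc_K$. Hence the differential of $F_j$ is
complex linear where $w$ is $K_j$-nonresonant, and that of $F$ where $w$
is $\infty$-nonresonant. By~\eqref{eq:dio},
\begin{equation}\label{eq:low}
\|w\|\le\tfrac12\gamma|k|^{-\tau-1}\quad\Longrightarrow\quad
|k\cdot(\omega^*+w)|\ge\tfrac12\gamma|k|^{-\tau}
\ge2\kappa e^{-|k|^{1/4}} .
\end{equation}
So only large harmonics matter when $w$ is small. In particular:
\begin{itemize}
\item[(N)] given $c',\tau'>0$, every sufficiently small $w$ such that
$|k\cdot(\omega^*+w)|\ge c'|k|^{-\tau'}$ for $0<|k|\le K$ is
$K$-nonresonant, and the required smallness does not depend on
$K\le\infty$.
\end{itemize}

By~\eqref{eq:wj} and~\eqref{eq:low}, $w_j$ is holomorphic on the disc
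$|z|<\varrho_j:=cK_j^{-\tau-1}$. Therefore the Taylor series of $w$ at
zero contains only powers of $z$, with coefficients in $W$. We call a
function \emph{flat} if its Taylor series at zero vanishes.

Suppose that $w$ is flat. The function $F(z,0)$ is holomorphic and is
$\Oc(\|w(z)\|)$, so it vanishes identically. Then $w\equiv0$, the vector
$\Omega(xe)$ is proportional to $\omega^*$, and~\eqref{eq:goal} holds.
This is the argument of~\cite{EFK} for the completely degenerate case.

Otherwise, let $v_1$ be the first non-zero Taylor coefficient of $w$ and
complete it to a basis $v_1,v_2$ of $W$. For some $q\ge1$,
\[
w=t\,v_1+u\,v_2,\qquad t(z)=z^q+\Oc(|z|^{q+1}),\qquad
u(z)=\Oc(|z|^{q+1}) .
\]
If $\dim W=1$, we put $v_2=0$ and $u=0$. Primes will denote derivatives
with respect to $x$. The curvature of the frequency curve is measured by
\[
\Wr=t'u''-t''u' .
\]
We define $t_j$, $u_j$, $\Wr_j$ from $w_j$ by the same formulas.

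\subsection{A dichotomy for the curvature}

\begin{lemma}\label{lem:dich}
If $u$ is flat, then at least one of the following holds as
$\delta\to0$:
\begin{itemize}
\item[(i)] $\meas\{x\in[\delta,2\delta]:u(x)\ne0\}=o(\delta)$;
\item[(ii)] $\meas\{x\in[\delta,2\delta]:
|\Wr(x)|\le\exp(-\delta^{-p})\}=o(\delta)$, for some $p>0$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $\dim W=2$.

\smallskip\noindent
\emph{Step 1: quantitative flatness.} With $b=1/(5\tau+5)$, we claim that
for small complex $z\neq0$
\begin{equation}\label{eq:gevrey}
|u(z)|+|u'(z)|\le\exp(-|z|^{-b}).
\end{equation}
Let $u_{j,n}$ be the Taylor coefficients of $u_j$. They satisfy
$|u_{j,n}|\varrho_j^n\le C$, and they tend to zero as $j\to\infty$
because $u$ is flat. Cauchy's estimate for $u_{i+1}-u_i$ gives, when
$n\le\sqrt{L_j}$,
\[
|u_{j,n}|\varrho_j^n\le C\sum_{i\ge j}e^{-L_i/2}
(\varrho_j/\varrho_{i+1})^n\le Ce^{-L_j/4}.
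\]
Hence $|u_j|\le C2^{-\sqrt{L_j}}$ on $|z|\le\varrho_j/2$.
By~\eqref{eq:wj}, $|u|+|u'|\le C\varrho_j^{-1}2^{-\sqrt{L_j}}$ on
$|z|\le\varrho_j/4$. For the largest $j$ such that $|z|\le\varrho_j/4$ we
have $\sqrt{L_j}\ge c|z|^{-1/(4\tau+4)}$, and~\eqref{eq:gevrey} follows.

We now fix the exponents
\[
B=8q+1,\qquad A=(B+1)/b,\qquad p=4qA+B+1,\qquad N=(4q+1)A+1 .
\]

\smallskip\noindent
\emph{Step 2: the obstruction to staying on the line.} Write
$F=F^1v_1+F^2v_2$. Let $T(z)$ be the small solution of $F^1(z,Tv_1)=0$,
and put $\psi(z)=F^2(z,T(z)v_1)$. Since $D_wF=\Id+\Oc(|z|)$ and
$F(z,Tv_1)-F(z,w(z))=\psi v_2$, for small $z$ we have
\begin{equation}\label{eq:psi}
|T-t|\le|u|,\qquad \tfrac12|u|\le|\psi|\le2|u| .
\end{equation}
In particular, the smooth functions $T$ and $t$ have the same Taylor
series.

For $\tau'>\tau$ and a small $x_0>0$, let $E$ be the set of
$x\in[0,x_0]$ such that
\[
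|k\cdot(\omega^*+T(x)v_1)|\ge\tfrac12\gamma|k|^{-\tau'}
\qquad\forall\,k\ne0 .
\]
It is closed and contains zero. Suppose that this inequality fails for
some $k$ at some $x\le\delta$. Then $|k|\ge c\delta^{-1/(\tau+1)}$
by~\eqref{eq:low}, and $|k\cdot v_1|\ge\frac12\gamma|k|^{-\tau}$ because
$|T|\le1$. Thus $k$ excludes an interval of values of $T$ of length at
most $2|k|^{\tau-\tau'}$. Since $|T(x)-T(x')|\ge c|x-x'|^q$ on
$[0,x_0]$, it excludes a set of $x$ of measure at most
$C|k|^{(\tau-\tau')/q}$. Summing over $k$, we can fix $\tau'$ so large
that
\begin{equation}\label{eq:E}
\meas([0,\delta]\setminus E)=\Oc(\delta^N).
\end{equation}

Let $\vartheta=\pi/(4q)$ and, for small $R$, define
\[
S_R=\{0<|z|<R,\ 0<\arg z<\vartheta\},\qquad
\Gamma=\Big\{z\in S_R:\ \dist(z,E)<\frac{\Im z}{\sin(\vartheta/4)}\Big\}.
\]
The open set $\Gamma$ contains every $z\in S_R$ such that
$\arg z>\vartheta/4$ or $\Re z\in E$. Integrating
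$\partial_y\Im T=\Re(qz^{q-1})+\Oc(|z|^q)$ from the real axis, we get
$\Im T(z)\ge c|z|^{q-1}\Im z$ on $S_R$. If $z\in\Gamma$ and $x_1$ is a
point of $E$ nearest to $z$, then $x_1\le2|z|$, and so
\[
|T(z)-T(x_1)|\le C|z|^{q-1}|z-x_1|\le C\,\Im T(z).
\]
Looking at imaginary parts, we also have
$|k\cdot v_1|\Im T(z)\le|k\cdot(\omega^*+T(z)v_1)|$. The triangle
inequality now gives
\begin{equation}\label{eq:cone}
|k\cdot(\omega^*+T(z)v_1)|\ge c\,|k\cdot(\omega^*+T(x_1)v_1)|
\ge c'|k|^{-\tau'}\qquad(z\in\Gamma,\ k\ne0).
\end{equation}
By (N), after reducing $R$, the functions $T$ and $\psi$ are holomorphic
on $\Gamma$. We may also assume $|\psi|\le1$.

\smallskip\noindent
\emph{Step 3: small curvature propagates into the sector.} Assume that
(ii) fails for our value of $p$. Then there are $\eta>0$ and a sequence
of values $\delta\to0$ for which the compact set
\[
Y=\{x\in[\delta,2\delta]:|\Wr(x)|\le\exp(-\delta^{-p})\}
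\]
has measure at least $\eta\delta$. Constants may now depend on $\eta$.
Take the least $j$ with $L_j\ge2\delta^{-p}$. Then
$K_j\le C\delta^{-2p}$ and $\|w-w_j\|_{C^2}\le C\exp(-\delta^{-p})$. By
\eqref{eq:gevrey} and~\eqref{eq:psi}, on $S_{3\delta}$ the difference
$w_j-Tv_1$ is smaller than any power of $\delta$. Hence \eqref{eq:cone}
and (N) show that $w_j(z)$ is $K_j$-nonresonant on
$\Gamma\cap S_{3\delta}$. So $w_j$ and $\Wr_j$ are holomorphic there.
With a suitable constant $C$, the continuous function $f=\Wr_j/C$
satisfies $|f|\le1$ on $\overline{S_{3\delta}}$ and
$|f|\le\exp(-\delta^{-p})$ on $Y$.

Let $\varpi_1(z)$ be the harmonic measure of $Y$ in $S_{3\delta}$, and
let $\varpi_2(z)$ be that of $[0,6\delta]\setminus E$ in the upper
half-plane. Set $O=\{z\in S_{3\delta}:\varpi_2(z)<1/2\}$. For
$z=x+iy\in S_{3\delta}$, the interval $[x-y,x+y]$ is contained in
$[0,6\delta]$ and has harmonic measure $1/2$ at $z$ in the half-plane. If
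$z\in O$, this interval must meet $E$. Thus $O\subset\Gamma$, and
\[
\log|f|+\delta^{-p}(\varpi_1-2\varpi_2)
\]
is subharmonic on $O$. Its upper limit is non-positive at every point of
$\partial O$. Indeed, $\varpi_2=1/2$ at the boundary points lying inside
$S_{3\delta}$; on $Y$ we have $\log|f|\le-\delta^{-p}$; and $\varpi_1$
tends to zero at the other points of $\partial S_{3\delta}$. By the
maximum principle, the function is non-positive on $O$.

Consider the segment
$\ell=\{\arg z=\vartheta/2,\ \delta^A\le|z|\le\delta\}$. The map
$z\mapsto(z/3\delta)^{4q}$ sends $S_{3\delta}$ onto the upper half of the
unit disc. It sends $\ell$ into the imaginary axis, and $Y$ to a subset
of $[3^{-4q},(2/3)^{4q}]$ of measure at least $c$. It follows that
$\varpi_1\ge c\delta^{4qA}$ on $\ell$. By~\eqref{eq:E},
$\varpi_2\le C\delta^{N-A}=C\delta^{4qA+1}$ on $\ell$. Therefore, for
small $\delta$, we have $\ell\subset O$ and
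\[
|\Wr_j|\le C\exp(-c\,\delta^{-B-1})\qquad\text{on }\ell .
\]
At the inner end of $\ell$, formula~\eqref{eq:gevrey} gives
$|u_j|+|u_j'|\le C\exp(-\delta^{-B-1})$. Along $\ell$ we have
$c\delta^{A(q-1)}\le|t_j'|\le C$ and $(u_j'/t_j')'=\Wr_j/(t_j')^2$.
Integrating twice and using~\eqref{eq:psi}, we obtain for small $\delta$
\begin{equation}\label{eq:small}
|\psi|\le\exp(-\delta^{-B})\qquad\text{on }\ell .
\end{equation}

\smallskip\noindent
\emph{Step 4: the obstruction vanishes.} The sector
$\Sigma=\{z\in S_R:\arg z>\vartheta/2\}$ is contained in $\Gamma$, has
opening $\pi/(8q)$, and has $\ell$ on its boundary. The harmonic measure
of $\ell$ at a fixed $z\in\Sigma$ is thus at least $c(z)\delta^{8q}$.
By~\eqref{eq:small} and the two-constants theorem,
$\log|\psi(z)|\le-c(z)/\delta$. Letting $\delta\to0$ along our sequence,
we get $\psi=0$ on $\Sigma$.

If $x\in E$ is positive and small, the vertical segment from $x$ to
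$\Sigma$ lies in $\Gamma$, apart from the point $x$ itself. Analytic
continuation and continuity give $\psi(x)=0$, hence $u(x)=0$.
By~\eqref{eq:E}, alternative (i) holds.
\end{proof}

\subsection{Measure of the resonant set and density of the invariant tori}

We need a standard estimate, of the type used by Pyartli~\cite{Pya}.

\begin{lemma}\label{lem:sub}
Let $g$ be a real function on an interval of length at most one, with
$\|g\|_{C^3}\le M$, and let $0<3\eps\le\beta\le1\le M$. Then, with an
absolute constant $C$,
\[
\meas\{|g|\le\eps,\ |g|+|g'|+|g''|\ge\beta\}
\le CM\beta^{-3/2}\eps^{1/2}.
\]
\end{lemma}

\begin{proof}
Split the interval into at most $7M/\beta$ pieces of length at most
$\beta/(6M)$. On a piece that meets the set, either $|g'|\ge\beta/6$
everywhere or $|g''|\ge\beta/6$ everywhere. In both cases the part of the
piece where $|g|\le\eps$ has measure at most $C(\eps/\beta)^{1/2}$.
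\end{proof}

For real $x>0$ put $g_k(x)=k\cdot(\omega^*+w(x))$ and
$J_k=|g_k|+|g_k'|+|g_k''|$. Note that $\|g_k\|_{C^3}\le C|k|$.
By~\eqref{eq:low}, on $[\delta,2\delta]$ the nonresonance condition can
fail only for $|k|\ge N_\delta:=c\delta^{-1/(\tau+1)}$. We claim that
there is $c_\delta>0$ such that, outside a subset of $[\delta,2\delta]$
of measure $o(\delta)$,
\begin{equation}\label{eq:trans}
J_k\ge e^{-|k|^{1/5}}\quad\text{for }|k|\ge N_\delta,\qquad\qquad
J_k\ge c_\delta|k|^{-\tau}\quad\text{for all }k\ne0 .
\end{equation}
The vector $(g_k,g_k',g_k'')$ is the image of
$(k\cdot\omega^*,k\cdot v_1,k\cdot v_2)$ under a bounded matrix with
determinant $\Wr$. Cramer's rule gives the first of the inequalities
\begin{equation}\label{eq:two}
J_k\ge c\,|\Wr|\,|k|^{-\tau},\qquad\qquad
J_k\ge\gamma|k|^{-\tau}-C|k|\,(|u|+|u'|).
\end{equation}
The second one follows from $|t/t'|\le1$ and from the identity
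\[
g_k-\frac{t}{t'}\,g_k'=k\cdot\omega^*
+\Big(u-\frac{t}{t'}\,u'\Big)\,k\cdot v_2 .
\]
There are three cases.
\begin{itemize}
\item If $u$ is not flat, it has a finite order $q'>q$. Then
$|\Wr|\ge c\delta^{q+q'-3}$, which is at least a fixed negative power of
$|k|$ when $|k|\ge N_\delta$. The first inequality in~\eqref{eq:two}
gives~\eqref{eq:trans}.
\item In case (i) of Lemma~\ref{lem:dich}, $u'$ vanishes at every
non-isolated zero of $u$. The second inequality in~\eqref{eq:two}
gives~\eqref{eq:trans} at these points.
\item In case (ii), consider the points where
$|\Wr|>\exp(-\delta^{-p})$. The first inequality gives the second part
of~\eqref{eq:trans}, and also $J_k\ge c|k|^{-\tau}\exp(-|k|^{1/6})$ for
$|k|>\delta^{-6p}$. For $|k|\le\delta^{-6p}$, the second inequality and
the flatness of $u$ give $J_k\ge\frac12\gamma|k|^{-\tau}$.
\end{itemize}
This proves the claim. By Lemma~\ref{lem:sub}, the points that
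satisfy~\eqref{eq:trans} and at which $w(x)$ is not $\infty$-nonresonant
form a set of measure at most
\[
C\sum_{|k|\ge N_\delta}|k|\exp\big(\tfrac32|k|^{1/5}
-\tfrac12|k|^{1/4}\big)=o(\delta).
\]
Next apply the same lemma, for large $|k|$, with
$\beta=c_\delta|k|^{-\tau}$ and $\eps=|k|^{-3\tau-2d-4}$. The resulting
bounds are $\Oc(|k|^{-d-1})$, hence summable. By the Borel--Cantelli
lemma, $\omega^*+w(x)$ is Diophantine at almost every point that
satisfies~\eqref{eq:trans} and at which $w(x)$ is $\infty$-nonresonant.
This completes the proof of~\eqref{eq:goal} and leads to our first main
result.

\begin{theorem}\label{thm:pos}
Let $H$ be a real analytic Hamiltonian of rank at most three; for
instance, one with three DOF, or with $2+m/2$ DOF for any $m$. Let
$\mathcal T$ be a KAM torus of $H$. Then the KAM tori of $H$ contained in
any given neighborhood of $\mathcal T$ fill a set of density one at
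$\mathcal T$.

More generally, let $H_\mu$ be a real analytic family with $H_0=H$, which
satisfies~\eqref{eq:V} for a fixed $V$ of dimension at most three. Then
the set of the $(P,Q,\mu)$ such that $(P,Q)$ lies on a KAM torus of
$H_\mu$ has density one at $\mathcal T\times\{0\}$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:coord} puts us in the setting of Section~\ref{sec:KAM}.
Summing~\eqref{eq:goal} over dyadic intervals, we see that the good
parameters have density one at the origin on every ray. They form a Borel
set, which has density one at $a=0$ by dominated convergence in polar
coordinates. By Proposition~\ref{prop:KAM}(a), the smooth map
\[
(I,\theta,\mu)\mapsto\big(Z(\theta;a,\Omega(a)),\mu\big),\qquad
a=(I,\mu),
\]
is the identity on $\{a=0\}$ and has invertible differential there. So it
is a diffeomorphism between neighborhoods of that torus. By
Proposition~\ref{prop:KAM}(d), each good $a$ corresponds to a KAM torus
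of $H_\mu$, which stays within distance $\Oc(\|a\|)$ of $\mathcal T$. The
first statement is the case $l=0$.
\end{proof}

\subsection{Application to the SQPR models with $2+2/2$ DOF}

The Hamiltonians recalled in Section~\ref{sec:model} have rank at most
three. Theorem~\ref{thm:pos} therefore strengthens the conclusions
of~\cite{ML} without any further computation.

\begin{corollary}\label{cor:ups}
Consider either SQPR model of \upsb, with or without relativistic
corrections. Let $\omega$ be a certified vector and $\mathcal T_\omega$
the torus of $\mathcal H_\omega$ provided by~\cite{ML}.
\begin{itemize}
\item[(a)] The KAM tori of the single Hamiltonian $\mathcal H_\omega$
fill a set of positive measure in the phase space. This set has density
one at $\mathcal T_\omega$ and at every other KAM torus of
$\mathcal H_\omega$, whatever its frequency and Diophantine constants.
\item[(b)] Let $R(P_1,P_2,Q;\mu)$ be real analytic near
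$\mathcal T_\omega\times\{0\}$ and vanish for $\mu=0$. Then, for a set of
$\mu$ of density one at zero, $\mathcal H_\omega+R$ has a set of KAM tori
of positive measure.
\end{itemize}
\end{corollary}

\begin{proof}
Part (a) is the first statement of Theorem~\ref{thm:pos}. Part (b)
follows from the second statement and Fubini's theorem.
\end{proof}

\section{Loss of KAM stability for Hamiltonians with rank four}
\label{sec:neg}

The notation of this section is independent of that of the previous two.
Let $d\ge4$ and $\omega^*\in\R^d\setminus\{0\}$. After permuting the
coordinates and rescaling time, we may assume $\omega_1^*=1$. Put
\[
\alpha(s)=(1,\ \omega_2^*+s,\ \omega_3^*+s^2),\qquad\nu=\omega_4^* .
\]
We shall construct vector fields on $\T^4$, polynomial in $s$, which are
conjugate to constant fields $(\alpha(s),\rho(s))$. The rotation number
$\rho$ will be locally constant and rational, except on very short
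intervals. This is possible because $\alpha$ is curved, so that the
solutions of the equations $k\cdot\alpha(s)=\nu$ are dense in the complex
plane.

For a disc $\Delta=\{|s-z|<r\}$, we denote by $2\Delta$ the concentric
closed disc of radius $2r$. For a function on $\partial\Delta$ we write
\[
f=\sum_{m\in\Z}f_m\Big(\frac{s-z}{r}\Big)^m,\qquad
\|f\|_\Delta=\sum_m|f_m| .
\]
This is a Banach algebra norm. Let $\Pi_\Delta f$ be the sum of the terms
with $m<0$. Among the functions of finite norm, we call $f$
\emph{regular} if $\Pi_\Delta f=0$, and a \emph{principal part} if
$\Pi_\Delta f=f$. We shall often use two elementary facts. A principal
part extends holomorphically outside $\Delta$, vanishes at infinity and
is bounded by its norm. A function holomorphic on $2\Delta$ is regular,
and its norm is at most twice its supremum on $2\Delta$.

\subsection{Construction of the rotation number}

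\begin{lemma}\label{lem:wolff}
Let $\mathcal R=\{R_-<|s-s_0|<R_+\}$ be an annulus contained in the unit
disc, with $s_0\in\R$ and $R_->0$, and let $\eps>0$. For every
sufficiently small real $h$ there is a countable family of discs
$\Delta$, of radii $r_\Delta$, which is invariant under conjugation and
whose doubles $2\Delta$ are disjoint subsets of $\mathcal R\setminus\R$.
There are also principal parts $\phi_\Delta$, vectors $k_\Delta\in\Z^3$
and numbers $\beta_\Delta>0$, with
\[
\|\phi_\Delta\|_\Delta\le\beta_\Delta^2,\qquad
\sum_\Delta\beta_\Delta\,r_\Delta^{-2}\,e^{2|k_\Delta|}\le\eps,
\]
such that $\phi=\sum_\Delta\phi_\Delta$ has the following properties:
\begin{itemize}
\item[(a)] $\phi(\bar s)=\overline{\phi(s)}$; moreover, $\phi=h$ for
$|s-s_0|\le R_-$ and $\phi=0$ for $|s-s_0|\ge R_+$;
\item[(b)] on $\partial\Delta$ we have
$\nu+\phi-k_\Delta\cdot\alpha=D_\Delta+\psi_\Delta$, where $D_\Delta$ is
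a polynomial, $\|1/D_\Delta\|_\Delta\le r_\Delta^{-2}$ and
$\|\psi_\Delta\|_\Delta\le\beta_\Delta^2$;
\item[(c)] $(D_\Delta+\psi_\Delta)^2$ is regular on $\partial\Delta$.
\end{itemize}
\end{lemma}

\begin{proof}
The discs come in generations $n\ge n_0$, with $n_0$ large. Put
$\eps_n=\exp(-n^{12})$ and assume $|h|\le\eps_{n_0}$. The constants below
depend only on $\mathcal R$ and $\omega^*$.

\smallskip\noindent
\emph{Step 1: the discs.} Let $R=(R_++R_-)/2$, $\ell=(R_+-R_-)/2$ and
\[
U_n=\big\{s\in\C:\ \big||s-s_0|-R\big|\ge\ell(1-1/n)\big\}.
\]
The set $U_n\setminus U_{n+1}$ consists of two annuli of width
$g_n=\ell/(n^2+n)$. Let $\gamma_n$ be the union of their middle circles.
Let $\chi$ be the indicator function of $\{|s-s_0|<R\}$, which is locally
constant near $U_n$.

Consider the points $z^0$ of the lattice $n^{-8}(\Z+i\Z)$ such that
$\dist(z^0,\gamma_n)\le g_n/9$ and $|\Im z^0|\ge g_n/20$. There are at
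most $Cn^{16}$ of them, and at least $cn^{12}$ lie within $g_n/9$ of any
given point of $\gamma_n$. With $K=n^{11}$ and $k=(k_1,k_2,K)$ we have
\[
\frac{k\cdot\alpha(s)-\nu-h\chi(z^0)}{K}=s^2+\frac{k_2}{K}\,s+
\frac{k_1+k_2\omega_2^*+K\omega_3^*-\nu-h\chi(z^0)}{K}.
\]
Choose first $k_2$ and then $k_1$ so that the coefficients differ by at
most $1/K$ from those of $(s-z^0)(s-\overline{z^0})$, making the same
choice for $z^0$ and $\overline{z^0}$. Then $|k|\le Cn^{11}$. Since
$|\Im z^0|\ge cn^{-2}$, the polynomial has roots $z,\bar z$ with
$|z-z^0|\le Cn^{-9}$.

We call these points $z$ the \emph{nodes} of generation $n$. Their mutual
distances are at least $n^{-8}/2$. To each node we attach the disc
$\Delta$ of center $z$ and radius $r_\Delta=n^{-8}/10$, the vector
$k_\Delta=k$, and the polynomial
\[
D_\Delta(s)=\nu+h\chi(z)-k\cdot\alpha(s)=-K(s-z)(s-\bar z).
\]
The doubled discs are disjoint, avoid $\R$, and lie in the interior of
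$U_n\setminus U_{n+1}$. Since $|s-\bar z|\ge2r_\Delta$ on $2\Delta$, we
have $\|1/D_\Delta\|_\Delta\le r_\Delta^{-2}$.

\smallskip\noindent
\emph{Step 2: approximation by simple fractions.} Let $G$ be holomorphic
near $U_n$, vanish at infinity and satisfy $G(\bar s)=\overline{G(s)}$.
We claim that there are numbers $c_z(G)$, indexed by the nodes of
generation $n$ and real linear in $G$, such that
$c_{\bar z}=\overline{c_z}$ and
\begin{equation}\label{eq:runge}
|c_z(G)|\le e^{Cn^{11}\log n}\sup_{U_n}|G|,\qquad
\sup_{U_{n+1}}\Big|G+\sum_z\frac{c_z(G)}{s-z}\Big|
\le\frac{\eps_{n+1}}{2\eps_n}\sup_{U_n}|G| .
\end{equation}
With the appropriate orientation of $\gamma_n$, for $s\in U_{n+1}$ we have
\[
G(s)=\frac1{2\pi i}\int_{\gamma_n}\frac{G(\zeta)}{\zeta-s}\,d\zeta .
\]
Put $N=13n^{11}$. Given $\zeta\in\gamma_n$, let $z_1,\dots,z_N$ be the
nearest nodes, ties being broken in a fixed order, and let
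$l_1,\dots,l_N$ be their Lagrange interpolation polynomials. Then
\[
\frac1{\zeta-s}=\sum_{i=1}^N\frac{l_i(\zeta)}{z_i-s}
+\frac1{\zeta-s}\prod_{i=1}^N\frac{\zeta-z_i}{s-z_i}.
\]
Here $|\zeta-z_i|\le g_n/8$, $|s-z_i|\ge3g_n/8$ and
$|l_i(\zeta)|\le(2n^8)^N$. Insert this identity in the Cauchy integral.
The sum defines the coefficients $c_z(G)$, and the remainder contributes
at most $Cn^23^{-N}\sup|G|$. Since $\eps_{n+1}/\eps_n\ge e^{-N}$ for
large $n$, we get~\eqref{eq:runge}. Replacing $c_z$ by
$(c_z+\overline{c_{\bar z}})/2$ gives the symmetry and preserves both
estimates.

\smallskip\noindent
\emph{Step 3: the nonlinear condition.} Consider families $e=(e_\Delta)$
of principal parts which contain only powers $m\le-2$ and satisfy
$e_{\bar\Delta}(\bar s)=\overline{e_\Delta(s)}$, where $\bar\Delta$ is
the conjugate disc. Those with finite norm
$\|e\|=\sup\eps_n^{-3/2}\|e_\Delta\|_\Delta$, where $n$ is the generation
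of $\Delta$, form a real Banach space. Given $e$, set $G_{n_0}=-h\chi$.
Define recursively, for the discs $\Delta$ of generation $n$,
\[
\phi_\Delta=\frac{c_z(G_n)}{s-z}+e_\Delta,\qquad
G_{n+1}=G_n+\sum_{\Delta\text{ of generation }n}\phi_\Delta .
\]
Let $M=\max(|h|/\eps_{n_0},\|e\|)$. By induction,
$\sup_{U_n}|G_n|\le M\eps_n$, because~\eqref{eq:runge} gives
\[
\sup_{U_{n+1}}|G_{n+1}|\le\tfrac12M\eps_{n+1}+Cn^{16}M\eps_n^{3/2}
\le M\eps_{n+1}.
\]
Hence $\|\phi_\Delta\|_\Delta\le M\eps_n^{19/20}$. Also, $G_n\to0$ on
$\bigcap U_n$, which proves (a).

For $\Delta$ of generation $n$, put $\psi_\Delta=\phi-h\chi$ on
$\partial\Delta$. This is the sum of $G_n$ and of all the
$\phi_{\Delta'}$ of generation at least $n$. Therefore
\begin{equation}\label{eq:psiD}
\Pi_\Delta\psi_\Delta=\phi_\Delta,\qquad
\|\psi_\Delta\|_\Delta\le M\eps_n^{9/10}.
\end{equation}
The recursion is linear in $(G_{n_0},e)$. So the same estimates show
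that, for fixed $h$, replacing $e$ by $\tilde e$ changes $\psi_\Delta$ by
at most $\|e-\tilde e\|\eps_n^{9/10}$ in norm.

Let $e'_\Delta$ be the part with $m\le-2$ of
$-\psi_\Delta^2/(2D_\Delta)$. Since
$r_\Delta^{-2}\eps_n^{9/5}\le\frac12\eps_n^{3/2}$, the map $e\mapsto e'$
is a contraction of the closed unit ball. Take its fixed point.
By~\eqref{eq:psiD}, the function $\psi_\Delta+\psi_\Delta^2/(2D_\Delta)$
then contains no power $m\le-2$. Multiplying it by $2D_\Delta$, which
vanishes at the center of $\Delta$, we find that
$2D_\Delta\psi_\Delta+\psi_\Delta^2$ is regular. This is (c).

Finally, put $\beta_\Delta=\eps_n^{2/5}$. Then (b) and the bound on
$\phi_\Delta$ hold. The sum in the statement is at most
$C\sum_{n\ge n_0}n^{32}\exp(Cn^{11}-\frac25n^{12})$, which is smaller
than $\eps$ for large $n_0$.
\end{proof}

Let $k_*\geq1$ be an absolute constant, to be fixed in
Subsection~\ref{sub:ham}. Choose two strictly monotone sequences in
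$(-1,1)$, tending to zero from opposite sides, whose terms $s_j$ are such
that $\omega_2^*+s_j$ is rational. For each $s_j$ pick $k^{(j)}\in\Z^3$
with $k^{(j)}\cdot\alpha(s_j)=0$ and $|k^{(j)}|\ge k_*$. Then pick an
open interval $I_j\ni s_j$ on which
\begin{equation}\label{eq:Ij}
|k^{(j)}\cdot\alpha(s)|<s^2e^{-|k^{(j)}|}.
\end{equation}
For every two consecutive terms of either sequence, we apply
Lemma~\ref{lem:wolff} to an annulus whose outer circle has them as the
ends of a diameter. We take the annulus so thin that its real points
belong to $\bigcup I_j$, and we choose $h$ so that $\nu+h$ is rational.
We also require that the values of $\eps$ used for the different annuli
add up to a small absolute constant $\eps_*$.

From now on $\Delta$ runs over the discs of all these annuli, and we set
\[
\rho=\nu+\sum_\Delta\phi_\Delta\qquad\text{on }\
\mathcal X=\C\setminus\bigcup\Delta .
\]
Note that $\R\subset\mathcal X$. The outer circles bound disjoint open
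discs. By Lemma~\ref{lem:wolff}(a), properties (b) and (c) therefore hold
with $\rho$ in place of $\nu+\phi$. Moreover, $\rho(0)=\nu$ and there is
$s_*>0$ such that, for real $s$,
\begin{equation}\label{eq:rat}
0<|s|\le s_*,\quad s\notin\textstyle\bigcup I_j
\qquad\Longrightarrow\qquad\rho(s)\in\mathbb Q .
\end{equation}

\subsection{Realization by an analytic family of vector fields}

\begin{proposition}\label{prop:field}
There is a real analytic family of vector fields
$X_s=(\alpha(s),f(x,y,s))$ on $\T^3\times\T$, polynomial in $s$, with
$X_0=(\omega_1^*,\dots,\omega_4^*)$ and the following property. For every
real $s$, the field $X_s$ is the image of the constant field
$\Omega(s)=(\alpha(s),\rho(s))$ under an analytic diffeomorphism $\Phi_s$
of $\T^4$ which preserves $x$. The map $\Phi_s$ depends continuously on
$s$, and $\Phi_s-\mathrm{id}$ is holomorphic and $\Oc(\eps_*)$ on the
strip $\|\Im\theta\|<2$, uniformly in $s$.
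\end{proposition}

\begin{proof}
Write $\partial_\alpha=\alpha(s)\cdot\partial_x$ and
$\Theta=\frac i2\rho\operatorname{diag}(1,-1)$. Throughout the proof,
$\|\Im x\|<2$. For $2\times2$ matrix functions define
\[
M^\star(x,s)=\begin{pmatrix}0&1\\1&0\end{pmatrix}
\overline{M(\bar x,\bar s)}\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
This operation preserves products, commutes with $\partial_\alpha$ and
fixes $\Theta$.

\smallskip\noindent
\emph{Step 1: local models.} Let $\Delta$ lie in the upper half-plane.
Omitting the index $\Delta$ from the scalar quantities, put
$u=\rho-k\cdot\alpha=D+\psi$ and
\[
J_\Delta=\begin{pmatrix}1&-\dfrac{\beta e^{ik\cdot x}}{u+D}\\[3mm]
\dfrac{u-D}{\beta}\,e^{-ik\cdot x}&1\end{pmatrix},\qquad
A_\Delta=\frac i2\begin{pmatrix}D+k\cdot\alpha&\beta e^{ik\cdot x}\\[2mm]
\dfrac{u^2-D^2}{\beta}\,e^{-ik\cdot x}&-D-k\cdot\alpha\end{pmatrix}.
\]
A direct computation gives, on $\partial\Delta$,
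\begin{equation}\label{eq:local}
\partial_\alpha J_\Delta+J_\Delta\Theta=A_\Delta J_\Delta .
\end{equation}
The matrix $A_\Delta$ is regular by Lemma~\ref{lem:wolff}(c). For the
conjugate disc we set $J_{\bar\Delta}=J_\Delta^\star$ and
$A_{\bar\Delta}=A_\Delta^\star$, so that the same properties hold. By
Lemma~\ref{lem:wolff}(b), $\|1/(u+D)\|_\Delta\le r_\Delta^{-2}$ and
$\|u-D\|_\Delta\le\beta^2$. Consequently,
\begin{equation}\label{eq:J}
\sum_\Delta\sup_x\|J_\Delta^{-1}-\Id\|_\Delta\le C\eps_* .
\end{equation}

\smallskip\noindent
\emph{Step 2: an algebra of series.} Let $\mathcal B_0$ be the space of
the functions $F=\sum F_\Delta$ on $\mathcal X$, where the $F_\Delta$ are
principal parts and $\|F\|:=4\sum\|F_\Delta\|_\Delta<\infty$. Since the
doubled discs are disjoint, we have $\|F\|_\Delta\le\|F\|$ and
$\Pi_\Delta F=F_\Delta$. If $\Delta\ne\Delta'$, the theorems of Morera
and Liouville give
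\[
F_\Delta G_{\Delta'}=\Pi_\Delta(F_\Delta G_{\Delta'})
+\Pi_{\Delta'}(F_\Delta G_{\Delta'}),
\]
and each summand has norm at most
$2\|F_\Delta\|_\Delta\|G_{\Delta'}\|_{\Delta'}$ on its own circle. The
product of two principal parts on the same circle is again a principal
part. Thus $\mathcal B_0$ is a Banach algebra without unit.

Multiplication by $s$ maps $\mathcal B_0$ into $\C+\mathcal B_0$, so
$\mathcal B=\C[s]+\mathcal B_0$ is an algebra as well. By the formula
$\Pi_\Delta F=F_\Delta$, \emph{an element of $\mathcal B$ which is
regular on every $\partial\Delta$ is a polynomial}. The same statements
hold for matrices.

\smallskip\noindent
\emph{Step 3: gluing.} By~\eqref{eq:J}, the linear equation
\[
B=\Id-\sum_\Delta\Pi_\Delta\big(B\,(J_\Delta^{-1}-\Id)\big)
\]
has a unique solution in $\Id+\mathcal B_0$, given by a Neumann series.
It is holomorphic in $x$ and satisfies $\|B-\Id\|\le C\eps_*$. By
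uniqueness, $B^\star=B$. The equation says that
$C_\Delta=BJ_\Delta^{-1}$ is regular on $\partial\Delta$. As $C_\Delta$
is close to the identity, its inverse is regular too. Define
\begin{equation}\label{eq:A}
A=(\partial_\alpha B+B\Theta)B^{-1}.
\end{equation}
For each $x$ this matrix belongs to $\mathcal B$. By~\eqref{eq:local}, on
$\partial\Delta$ it equals
$(\partial_\alpha C_\Delta+C_\Delta A_\Delta)C_\Delta^{-1}$, which is
regular. Hence $A$ is a polynomial in $s$. Its growth at infinity shows
that the degree is at most one. Its coefficients are holomorphic in $x$,
because $A(x,s)$ is so for each real $s$.

Now replace $B(x,s)$ by $B_0(x)^{-1}B(x,s)$, where $B_0(x)=B(x,0)$. The
matrix~\eqref{eq:A} becomes $B_0^{-1}AB_0-B_0^{-1}\partial_\alpha B_0$,
which is still a polynomial in $s$. Keeping the names $A$ and $B$, we
have $B(x,0)=\Id$, $A(x,0)=\frac i2\nu\operatorname{diag}(1,-1)$,
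$B^\star=B$ and $A^\star=A$.

\smallskip\noindent
\emph{Step 4: the projective action.} For real $s$, define
$\Phi_s(x,\eta)=(x,y)$ by
\[
e^{iy}=\frac{B_{11}e^{i\eta}+B_{12}}{B_{21}e^{i\eta}+B_{22}} .
\]
This map is real because $B^\star=B$, and it satisfies the stated bound
because $B-\Id=\Oc(\eps_*)$. If $\dot x=\alpha(s)$ and
$\dot\eta=\rho(s)$, then by~\eqref{eq:A} the vector
$v=B\,(e^{i\eta/2},e^{-i\eta/2})^T$ solves $\dot v=Av$. Since
$e^{iy}=v_1/v_2$, we get $\dot y=f$, where
\[
f=-i\big(A_{11}-A_{22}+A_{12}e^{-iy}-A_{21}e^{iy}\big).
\]
This function is real analytic, polynomial in $s$, and equal to $\nu$ for
$s=0$.
\end{proof}

\subsection{The Hamiltonian and the escape of almost every orbit}
\label{sub:ham}

Write $\theta=(x,y)=(Q_1,\dots,Q_4)$ and $p=(P_1,\dots,P_4)$. Consider
the real analytic potential
\[
U(\theta)=\sum_{k\in\Z^3}e^{-|k|/2}e^{ik\cdot x}
+\sum_{l\in\Z^4}e^{-3|l|}\big(\xi_l\cos(l\cdot\theta)
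+\xi_l'\sin(l\cdot\theta)\big),\qquad \xi_l,\xi_l'\in[0,1],
\]
and let $\widehat U_s(l)$ be the Fourier coefficients of
$U_s=U\circ\Phi_s$. The first sum is not changed by $\Phi_s$. The second
one, composed with $\Phi_s$, is bounded by an absolute constant on the
strip of width one. So there is an absolute constant $k_*$ such that
\begin{equation}\label{eq:coef}
|\widehat U_s(k,0)|\ge e^{-|k|/2}-Ce^{-|k|}\ge e^{-|k|}
\qquad\text{for }k\in\Z^3,\ |k|\ge k_* .
\end{equation}

We can also arrange that
\begin{equation}\label{eq:nonzero}
\text{for almost every real }s,\qquad
\widehat U_s(l)\ne0\quad\forall\,l\in\Z^4 .
\end{equation}
Indeed, take the $\xi_l,\xi_l'$ independent and uniformly distributed.
For fixed $s$ and $l$, the coefficient $\widehat U_s(l)$ is an affine
function of them. It is not constant, since the functions
$F\circ\Phi_s$, with $F$ a trigonometric polynomial, are dense in
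$C(\T^4)$. Hence it vanishes with probability zero. By Fubini's theorem
almost every choice satisfies~\eqref{eq:nonzero}, and we fix one.

We now identify the parameter $s$ with the energy. Set
\[
G_s(P,Q)=X_s(\theta)\cdot p+\sum_{i>4}\omega_i^*P_i+s^2U(\theta)-s .
\]
At $P=0$, $s=0$ we have $G_s=0$, $\partial_sG_s=-1$ and
$\partial_PG_s=\omega^*$. So the equation $G_s(P,Q)=0$ defines a real
analytic function $s=H(P,Q)$ near $\{P=0\}$, with
\[
H=\omega^*\cdot P+\Oc(\|P\|^2),\qquad
\nabla H=\frac{\nabla G_s}{-\partial_sG_s}\bigg|_{s=H}.
\]
Thus $\partial_PH$ lies in the span of $\omega^*$ and of the second,
third and fourth coordinate vectors. Choose $r_*>0$ small, so that
$|H|\le s_*$ and $\frac12\le-\partial_sG_s\le2$ on
$\mathcal N=\{\|P\|\le r_*\}$. In $\mathcal N$, the orbits of $H$ with
energy $s$ are orbits of $G_s$, travelled at a comparable speed.

Suppose that a forward or backward half-orbit with energy $s\ne0$ stays
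in $\mathcal N$. In the canonical variables given by
$\theta=\Phi_s(\varphi)$ and $\tilde p=D\Phi_s(\varphi)^Tp$, the
corresponding motion under $G_s$ satisfies
\[
\varphi(t)=\varphi_0+t\,\Omega(s),\qquad
\dot{\tilde p}=-s^2\nabla U_s(\varphi(t)).
\]
If $r_*$ is small, then $\|\tilde p\|\le1$ along this half-orbit. Multiply
the second equation by $e^{-i\lambda t}$, with $\lambda\in\R$, average
over a long time interval and integrate the left side by parts. In the
limit we obtain
\begin{equation}\label{eq:bohr}
s^2\,\Big\|\sum_{l\cdot\Omega(s)=\lambda}l\,\widehat U_s(l)\,
e^{il\cdot\varphi_0}\Big\|\le|\lambda| .
\end{equation}

Assume first that the components of $\Omega(s)$ are rationally
independent. The first one equals one, so~\eqref{eq:rat} implies that
$s\in I_j$ for some $j$. For $\lambda=k^{(j)}\cdot\alpha(s)$, the sum
in~\eqref{eq:bohr} reduces to the single term $l=(k^{(j)},0)$. Then
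\eqref{eq:coef} and~\eqref{eq:bohr} contradict~\eqref{eq:Ij}.

Hence $l\cdot\Omega(s)=0$ for some $l\ne0$. Take $\lambda=0$.
By~\eqref{eq:nonzero}, outside a null set of values of $s$, the sum
in~\eqref{eq:bohr} is an analytic function of $\varphi_0$ which is not
identically zero. The initial angles must lie in its zero set, which has
measure zero.

The set of the points of $\mathcal N$ with a half-orbit contained in
$\mathcal N$ is closed. Since $\partial_{P_1}H>0$, we can use
$(H,P_2,\dots,P_d,Q)$ as coordinates, and Fubini's theorem shows that
this set has measure zero. We have proved our second main result.

\begin{theorem}\label{thm:neg}
For every $d\ge4$ and every $\omega^*\in\R^d\setminus\{0\}$ there are
$r_*>0$ and a Hamiltonian
\[
H(P,Q)=\omega^*\cdot P+\Oc(\|P\|^2)
\]
of rank at most four, real analytic near
$\mathcal N=\{\|P\|\le r_*\}\times\T^d$, such that the orbit of almost
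every point of $\mathcal N$ leaves $\mathcal N$ both in the future and in
the past. In particular, the union of all the invariant tori contained in
$\mathcal N$, of any regularity and with any dynamics, has measure zero.
\end{theorem}

Two variants follow from the same argument. For $d\ge5$ one can use the
first integral $s=P_5$ in place of the energy, by taking
\[
H=X_{P_5}(\theta)\cdot p+\sum_{i>4}\omega_i^*P_i+P_5^2\,U(\theta).
\]
This gives counterexamples that are polynomial in the actions and have
$4+m/2$ DOF, for every $m\ge1$. For $d\ge6$ one can use two angles of the
type of $y$, built from two families of intervals $I_j$ with disjoint
unions, together with $s=P_6$ and a random potential on $\T^5$. The
frequency vector is then resonant for every small $s\ne0$, and
\eqref{eq:bohr} with $\lambda=0$ needs only the boundedness of
$\tilde p$. So almost every orbit with small $P_6$ is unbounded.

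For Diophantine $\omega^*$, Theorems~\ref{thm:pos} and~\ref{thm:neg}
together give the exact range of validity of the conjecture.

\begin{corollary}
Herman's conjecture for analytic KAM tori holds with $d$ degrees of
freedom if and only if $d\le3$. It holds for all the Hamiltonians of rank
at most $r$ if and only if $r\le3$.
\end{corollary}

\end{document}
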